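\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Open problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\trans}{\mathsf T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
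\DeclareMathOperator{\area}{area}

\title{Stochastic Domination of Gaussian Maxima under a Rank Constraint:
Optimality of the Cross-Polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a $2d\times2d$ correlation matrix of rank at most $d$, let
$\xi\sim\cN(0,G)$, and let $Z_1,\ldots,Z_d$ be independent standard Gaussians.
We prove
\[
  \max_{i\leq2d}\xi_i\leq_{\mathrm{st}}\max_{j\leq d}|Z_j|.
\]
The two distribution functions agree at a positive threshold only when $G$ is
the Gram matrix of a regular cross-polytope.  This solves Mulgund's
rank-constrained problem for $2d$ vectors in every dimension $d$.  It follows
that the biorthogonal code is the unique best code with $2d$ equal-energy
signals in $\R^d$ at every signal-to-noise ratio, that the regular
cross-polytope has the largest mean width among polytopes with $2d$ vertices in
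the unit ball, and that the cube solves the isoperimetric problem for convex
polytopes with $2d$ facets.

The proof bounds the second moment of a circumscribed polyhedron of least
Gaussian measure, using a sharp inequality for the endpoint value of a
log-concave density on the line.  The same argument gives a rank-sensitive
bound for every rank, and it strengthens Mulgund's original comparison to the
monotonicity of a ratio of distribution functions.
\end{abstract}

\section{Introduction}

Suppose that one of $m$ equally likely signals
$\lambda u_1,\ldots,\lambda u_m$, where the $u_i$ are unit vectors in $\R^d$,
is observed in standard Gaussian noise.  If $G$ is the Gram matrix of the
$u_i$, maximum-likelihood decoding succeeds with probability
\begin{equation}\label{eq:ml}
  P_{\mathrm c}=\frac{e^{-\lambda^2/2}}{m}\,
  \E\exp\Bigl\{\lambda\max_i\xi_i\Bigr\},\qquad \xi\sim\cN(0,G);
\end{equation}
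see \cite[Section~3.1]{Mul26a}.  Mulgund \cite{Mul26a} proved the Weak Simplex
Conjecture: the regular simplex is optimal whenever it fits, that is, for
$m\leq d+1$.  With $J=\one\one^{\trans}$, his main theorem says that
\begin{equation}\label{eq:mulgund}
  \Pp\{X\leq c\one\}\geq\Phi(c)^m\qquad(c\in\R)
\end{equation}
for $X\sim\cN(0,R)$ and every correlation matrix $R\succeq J/m$.  These are the
matrices $R=\frac{m-1}{m}G+\frac1mJ$ with $G$ a correlation matrix, and the
regular simplex corresponds to $R=I_m$.

This theorem and its later refinements \cite{Mul26b,JLTW26} take no account of
the rank of $G$.  Once $m>d+1$, their extremal configuration no longer exists
in $\R^d$ and their bounds are not attained.  Finding the sharp comparison
under the constraint $\rank G\leq d$ is posed in
\cite[Open problem~8.2]{Mul26a} and again in \cite[Problem~7.2]{Mul26b}.

We solve this problem for $m=2d$.  If $\rank G\leq d$, then
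\begin{equation}\label{eq:intro-main}
  \Pp\{\xi\leq t\one\}\geq\bigl(2\Phi(t)-1\bigr)^d\qquad(t>0),
\end{equation}
and equality holds only for the Gram matrix of
$\pm e_1,\ldots,\pm e_d$.  No symmetry is assumed of the competing vectors.
In the normalization of \eqref{eq:mulgund}, if $m=2d\geq4$ and
$\rank(R-J/m)\leq d$, the right side of \eqref{eq:mulgund} improves to the best
possible value,
\begin{equation}\label{eq:intro-smoothed}
  \Pp\{X\leq c\one\}\geq
  \E\Bigl(2\Phi\Bigl(\frac{\sqrt m\,c-B}{\sqrt{m-1}}\Bigr)-1\Bigr)_+^d
  >\Phi(c)^m,\qquad B\sim\cN(0,1).
\end{equation}

By \eqref{eq:ml}, inequality \eqref{eq:intro-main} shows that the biorthogonal
code is optimal at every $\lambda>0$.  Integrating it in $t$ gives the
mean-width inequality for the cross-polytope.  Letting $t\downarrow0$ shows
that a polytope with $2d$ facets around the unit ball has volume at least
$2^d$, and hence that the cube has the least isoperimetric quotient among
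polytopes with $2d$ facets.

Two further results come from the same method.  For arbitrary $m>d$ we obtain a
lower bound that depends on $m/d$ and, for fixed $m/d$ and $t$, exceeds the
regular-simplex bound by a factor exponential in $m$.  It is attained only when
$m=2d$.  With no rank hypothesis, we show that the ratio of the two sides of
\eqref{eq:mulgund} is nonincreasing in $c$.

\subsection{Proof idea}

The left side of \eqref{eq:intro-main} is the Gaussian measure of the
polyhedron $K=\{x:\ip{u_i}{x}\leq t\text{ for all }i\}$.  Let $\mu$ be Gaussian
measure conditioned on $K$, and let $\Sigma=\int xx^{\trans}d\mu$.  By scaling,
\[
  t\,\frac{d}{dt}\log\gamma_d(K)=d-\tr\Sigma.
\]
Both sides of \eqref{eq:intro-main} tend to one as $t\to\infty$.  It is
therefore enough to show, for each $t$, that a polyhedron of least measure has
$\tr\Sigma$ at least as large as the cube has.

At a minimizer, the Gaussian barycenter of each facet is the point where the
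facet touches the inscribed ball.  The divergence theorem then gives
\[
  t\sum_i a_iu_iu_i^{\trans}=I_d-\Sigma,
\]
where $a_i$ is the value at $t$ of the density $p_i$ of $\ip{u_i}{x}$ under
$\mu$.  The function $p_i/\varphi$ is log-concave.  For such densities we prove
that, with constants $\kappa,\nu>0$,
\[
  \int(x^2+\kappa x)\,p_i\geq\int x^2q+\nu\Bigl(1-\frac{q(t)}{a_i}\Bigr),
\]
where $q$ is the corresponding marginal of the cube.  We multiply by $a_i$ and
sum.  The linear terms have a favorable sign, and the quadratic terms add up to
$\tr(\Sigma-\Sigma^2)/t$.  The inequality $\tr\Sigma^2\geq(\tr\Sigma)^2/d$ then
yields the required bound on $\tr\Sigma$.

\subsection{Relation to prior work}

The equality cases of \eqref{eq:mulgund} were found independently by Mulgund
\cite{Mul26a} and by Su, Yang, Xu, and I \cite{SYXI26}.  Mulgund \cite{Mul26b}
then proved that the regular simplex gives the stochastically largest maximum
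among all correlation matrices $G$, without passing to $R$.  Jin, Li, Tan, and
Wang \cite{JLTW26} proved the stronger statement for $m\leq d+1$ equal caps on
the sphere.

For $m=2d$, the case $d=3$ of \eqref{eq:intro-main} follows from Fejes T\'oth's
moment theorem, and he also proved that the cube is the best polyhedron with
six faces \cite{FT64}; see \cite{LS66} for the coding problem in $\R^3$.  When
the vectors are assumed to form antipodal pairs, \eqref{eq:intro-main} is a
case of \v{S}id\'ak's inequality \cite{Sid67}, which Balitskiy, Karasev, and
Tsigler \cite{BKT17} applied to antipodal codes.  Cohn and Kumar \cite{CK07}
proved that the cross-polytope is universally optimal for pair energies, and
Zlatanov \cite{Zla26} deduced that it has the best leading coefficient of the
error probability as $\lambda\to\infty$.  Kabluchko, Litvak, and Zaporozhets
\cite{KLZ17} showed that its mean width is close to that of the regular simplex
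with as many vertices.  Ball, B\"or\"oczky, and Naor \cite{BBN25} determined
the least isoperimetric quotient for a given number of facets up to universal
factors.  We know of no earlier proof of \eqref{eq:intro-main}, or of the exact
coding, mean-width, and isoperimetric statements below, for $d\geq4$.

Several ingredients are borrowed.  Comparing threshold derivatives at a
minimizing configuration is the strategy of \cite{Mul26b}.  There the
derivative is bounded from below by induction on the facets; here it is bounded
from above, without induction.  The barycenter condition is the Gaussian form
of Lindel\"of's condition for optimal polyhedra \cite{Lin69,FT64}.  Our
comparison densities are two-sided versions of the centered truncated
exponentials of \cite{Mul26a}.  The trace inequality is the one behind the
Welch bound \cite{Wel74}, and the differential inequality in
Lemma~\ref{lem:transport} comes from the same computation as Caffarelli's
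contraction theorem \cite{Caf00}.

\subsection{Organization}

Section~\ref{sec:results} states the results.  Section~\ref{sec:polyhedra}
derives the moment identities for a minimizing polyhedron,
Section~\ref{sec:endpoint} proves the one-dimensional inequality, and
Section~\ref{sec:moment} combines the two.  The comparison theorems are proved
in Section~\ref{sec:proof} and applied in Section~\ref{sec:applications}.
Section~\ref{sec:questions} describes what remains open.
Appendix~\ref{app:ratio} proves the monotone-ratio form of \eqref{eq:mulgund}.

\section{Main results}\label{sec:results}

We use $\varphi$ and $\Phi$ for the standard normal density and distribution
function and $\gamma_d$ for standard Gaussian measure on $\R^d$.  Inequalities
between vectors hold in each coordinate, and $U\leq_{\mathrm{st}}V$ means that
$\Pp\{U\leq t\}\geq\Pp\{V\leq t\}$ for all $t$.  The $m\times m$ correlation
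matrices of rank at most $d$ are exactly the Gram matrices of $m$ unit vectors
in $\R^d$.  We call $G$ a \emph{cross-polytope matrix} if it is the Gram matrix
of $\pm e_1,\ldots,\pm e_d$, listed in some order.

\begin{theorem}\label{thm:main}
Let $G$ be a $2d\times2d$ correlation matrix of rank at most $d$, and let
$\xi\sim\cN(0,G)$.  Then
\begin{equation}\label{eq:main}
  \Pp\{\xi\leq t\one\}\geq\bigl(2\Phi(t)-1\bigr)^d\qquad(t>0).
\end{equation}
Equivalently, $\max_i\xi_i\leq_{\mathrm{st}}\max_{j\leq d}|Z_j|$ for
independent standard Gaussians $Z_j$.  For each fixed $t>0$, equality holds in
\eqref{eq:main} if and only if $G$ is a cross-polytope matrix.
\end{theorem}

\begin{remark}\label{rem:between}
No theorem of this form can hold for $d+2\leq m<2d$.  In that range Zlatanov
\cite{Zla26} shows that every fixed code is strictly suboptimal for all large
$\lambda$, so by \eqref{eq:ml} no single matrix has a stochastically largest
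maximum.  Together with \cite[Theorem~1.1]{Mul26b}, Theorem~\ref{thm:main}
therefore completes the picture for $2\leq m\leq2d$: a stochastically largest
maximum exists in rank at most $d$ if and only if $m\leq d+1$ or $m=2d$.
\end{remark}

To state the bound for other ranks, fix $\beta>1$ and $t>0$.  By
Lemma~\ref{lem:matched} below, there is exactly one probability density $q$
that is proportional to $e^{\theta x-x^2/2}$ on an interval $[-L,t]$, vanishes
elsewhere, and satisfies
\[
  \int xq(x)\,dx=0,\qquad \int x^2q(x)\,dx=1-\beta t\,q(t).
\]
Write $A_\beta(t)=q(t)$.  For $\beta=2$ one has $\theta=0$, $L=t$, and
$A_2(t)=\varphi(t)/(2\Phi(t)-1)$.

\begin{theorem}\label{thm:ranks}
Let $m>d\geq2$, let $G$ be an $m\times m$ correlation matrix of rank at most
$d$, and let $\xi\sim\cN(0,G)$.  Then
\begin{equation}\label{eq:ranks}
  \Pp\{\xi\leq t\one\}\geq
  \exp\Bigl\{-m\int_t^\infty A_{m/d}(y)\,dy\Bigr\}\qquad(t>0).
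\end{equation}
The inequality is strict unless $m=2d$ and $G$ is a cross-polytope matrix.
\end{theorem}

Remark~\ref{rem:gain} compares \eqref{eq:ranks} with the regular-simplex bound.
The next theorem has the same hypothesis as \eqref{eq:mulgund}, and it gives
\eqref{eq:mulgund} on letting $c\to\infty$.

\begin{theorem}\label{thm:ratio}
Let $m\geq2$, let $R\succeq J/m$ be an $m\times m$ correlation matrix, and let
$X\sim\cN(0,R)$.  Then $\Pp\{X\leq c\one\}/\Phi(c)^m$ is a nonincreasing
function of $c\in\R$.
\end{theorem}

\subsection{Consequences for Gaussian maxima and biorthogonal codes}

\begin{corollary}\label{cor:monotone}
Under the hypotheses of Theorem~\ref{thm:main}, let $\psi:\R\to\R$ be
nondecreasing and such that both expectations below are finite.  Then
\[
  \E\psi\Bigl(\max_i\xi_i\Bigr)\leq\E\psi\Bigl(\max_{j\leq d}|Z_j|\Bigr).
\]
If $\psi$ is strictly increasing, equality holds only for cross-polytope
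matrices.
\end{corollary}

The choice $\psi(x)=e^{\lambda x}$ answers \cite[Open problem~8.2]{Mul26a} for
$m=2d$.  In particular, the maximizer does not depend on $\lambda$.

\begin{corollary}[Optimality of biorthogonal codes]\label{cor:codes}
For any $2d$ unit vectors in $\R^d$ and any $\lambda>0$, the probability
\eqref{eq:ml} of correct decoding satisfies
\[
  P_{\mathrm c}\leq\int_0^\infty\bigl(2\Phi(y)-1\bigr)^{d-1}\varphi(y-\lambda)\,dy.
\]
Equality holds if and only if the vectors are an orthonormal basis together
with its negatives.
\end{corollary}

\subsection{Geometric consequences}

\begin{corollary}[Mean width]\label{cor:width}
Among convex hulls of at most $2d$ points in the unit ball of $\R^d$, the mean
width is maximized exactly by the inscribed regular cross-polytopes.
\end{corollary}

\begin{corollary}[The isoperimetric problem for $2d$ facets]\label{cor:cube}
Let $d\geq2$, and let $P\subset\R^d$ be a convex polytope with nonempty
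interior and at most $2d$ facets.
\begin{enumerate}
\item[(i)] If $P$ contains the unit ball, then $\vol(P)\geq2^d$, with equality
only for a cube circumscribed about that ball.
\item[(ii)] In all cases $\area(\partial P)\geq2d\,\vol(P)^{(d-1)/d}$, with
equality if and only if $P$ is a cube.
\end{enumerate}
\end{corollary}

\section{From correlation matrices to circumscribed polyhedra}
\label{sec:polyhedra}

We treat Gaussian and Lebesgue measure together, since the latter is needed for
the equality cases of Corollary~\ref{cor:cube}.  Fix $\eps\in\{0,1\}$ and put
$w(x)=e^{-\eps|x|^2/2}$.  For $d\geq2$, $u=(u_1,\ldots,u_m)\in(S^{d-1})^m$, and
$t\in\R$, let
\[
  K=K(u,t)=\{x\in\R^d:\ip{u_i}{x}\leq t\text{ for all }i\},
  \qquad W=W(u,t)=\int_Kw.
\]
If $G$ is the Gram matrix of $u$, then $\Pp\{\xi\leq t\one\}=\gamma_d(K)$,
which is $(2\pi)^{-d/2}W$ for $\eps=1$.

\subsection{Facet masses and marginals}

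Call $(u,t)$ \emph{admissible} if the $u_i$ are distinct, $K$ has nonempty
interior, and $W<\infty$.  The hyperplanes $\{\ip{u_i}{x}=t\}$ are then
distinct, and $K$ is bounded if $\eps=0$.  Let $\mu$ be the probability measure
with density $w/W$ on $K$, and let $K_i=K\cap\{\ip{u_i}{x}=t\}$.  Integrals over
$K_i$ refer to $(d-1)$-dimensional measure.  Define
\[
  a_i=\frac1W\int_{K_i}w,\qquad b=\int x\,d\mu,\qquad
  \Sigma=\int xx^{\trans}d\mu,
\]
and let $p_i$ be the density of $\ip{u_i}{x}$ under $\mu$.

Let $\cP_\eps(t)$ be the class of probability densities $p$ on $\R$ that are
positive and continuous on some interval $(\ell,t]$ with $-\infty\leq\ell<t$,
vanish elsewhere, and have $e^{\eps x^2/2}p(x)$ log-concave.  We ignore the
value of a density at the left endpoint $\ell$.  Being log-concave, these
densities have finite moments.

\begin{lemma}\label{lem:identities}
Let $(u,t)$ be admissible.  If $a_i>0$, then $p_i\in\cP_\eps(t)$ and
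$p_i(t)=a_i$.  Moreover,
\begin{equation}\label{eq:divergence}
  \sum_ia_iu_i=-\eps b,\qquad
  \frac1W\sum_iu_i\Bigl(\int_{K_i}xw\Bigr)^{\trans}=I_d-\eps\Sigma.
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:marginal}
  p_i(s)=\frac{e^{-\eps s^2/2}}{W}\int_{u_i^\perp}\one_K(su_i+y)\,w(y)\,dy.
\end{equation}
Marginals of log-concave functions are log-concave \cite{Pre73}, so the
integral is log-concave in $s$, and hence continuous in the interior of its
support.  Clearly $p_i(s)=0$ for $s>t$ and $p_i(t)=a_i$.  For almost every $y$,
the point $tu_i+y$ lies on none of the other bounding hyperplanes.  Dominated
convergence therefore gives left continuity at $t$.

Since $\nabla w=-\eps xw$, the identities \eqref{eq:divergence} follow from the
divergence theorem on $K$, applied to the fields $w(x)e_k$ and $x_lw(x)e_k$.
If $K$ is unbounded, then $\eps=1$; intersect $K$ with a large ball and let its
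radius tend to infinity.
\end{proof}

\subsection{Minimizers are stationary}

Now let $t>0$.  If the $u_i$ are distinct, then $tu_i$ satisfies all
constraints other than the $i$th strictly, so $a_i>0$.  We call an admissible
pair $(u,t)$ \emph{stationary} if
\[
  \int_{K_i}xw=tu_i\int_{K_i}w\qquad(1\leq i\leq m).
\]
For a stationary pair, the second identity in \eqref{eq:divergence} reads
\begin{equation}\label{eq:frame}
  t\sum_ia_iu_iu_i^{\trans}=I_d-\eps\Sigma.
\end{equation}

\begin{lemma}\label{lem:stationary}
Let $t>0$.  If $u$ minimizes $W(\cdot,t)$ over $(S^{d-1})^m$ and
$W(u,t)<\infty$, then $(u,t)$ is stationary.
\end{lemma}

\begin{proof}
Suppose that $u_i=u_j$ with $i\neq j$.  Choose a unit vector $e$ different from
all the $u_k$.  Then $te$ is an interior point of $K$, so replacing $u_i$ by
$e$ strictly decreases $W$.  Thus the $u_i$ are distinct, and $(u,t)$ is
admissible.

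Fix $i$ and $v\perp u_i$, and replace $u_i$ by
$(u_i+\delta v)/\sqrt{1+\delta^2|v|^2}$.  For $x=su_i+y$ with $y\in u_i^\perp$,
the $i$th constraint becomes
\[
  s\leq s_\delta(y):=t\sqrt{1+\delta^2|v|^2}-\delta\ip vy.
\]
If $K'$ is the intersection of the other half-spaces, then $W$ changes by
\[
  \int_{u_i^\perp}\int_t^{s_\delta(y)}(\one_{K'}w)(su_i+y)\,ds\,dy.
\]
For almost every $y$, the integrand is continuous at $s=t$.  For $\eps=1$ and
$|\delta|\leq1$, the inner integral is at most a constant times
$|\delta|(1+|y|)e^{-|y|^2/2}$ in absolute value.  For $\eps=0$ and small
$\delta$, the perturbed polytopes stay in a fixed ball, so the inner integral
is $O(|\delta|)$ and has bounded support.  By dominated convergence, the
derivative of $W$ at $\delta=0$ is $-\int_{K_i}\ip vxw$.  It vanishes for every
$v\perp u_i$ by minimality.  Since $\ip{u_i}{x}=t$ on $K_i$, this proves
stationarity.
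\end{proof}

\section{A one-dimensional endpoint inequality}\label{sec:endpoint}

In this section $q$ is a probability density of the form
\begin{equation}\label{eq:reference}
  q(x)=Ce^{\theta x-\eps x^2/2}\quad\text{on }(-L,t],
  \qquad q=0\quad\text{elsewhere}.
\end{equation}
In the first subsection we allow $L=\infty$.  We compare a general
$p\in\cP_\eps(t)$ with $q$ through the increasing map that transports $q$ to
$p$.

\subsection{A comparison principle for the transport map}

Define
\[
  \cL f=f''+(\theta-\eps x)f'-2\eps f.
\]
By a \emph{solution} we mean a smooth function $h$ on $\R$ with $\cL h=0$.
Solutions form a two-dimensional space.

The operator $\cL$ obeys the maximum principle.  Namely, let $f$ be continuous
on a compact interval, locally Lipschitz in its interior, and nonpositive at
both ends.  If $\cL f\geq0$ in the sense of distributions, then $f\leq0$.
Indeed, put $\varrho(x)=e^{\theta x-\eps x^2/2}$.  On a component of $\{f>0\}$
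we would have $(\varrho f')'\geq2\eps\varrho f\geq0$.  There $f$ would be a
positive convex function of the variable $\int dx/\varrho$ that vanishes at
both ends, which is impossible.

Applying this to $\pm h$ shows that a nonzero solution has at most one zero.
It changes sign at that zero, by uniqueness for the initial value problem.  It
also follows that exactly one solution takes prescribed values at two given
points.

\begin{lemma}\label{lem:transport}
Let $p\in\cP_\eps(t)$, let $T$ be the increasing map on $(-L,t]$ that
transports $q$ to $p$, and put $\eta=T'-1$.  Then $\eta$ is continuous,
$T(t)=t$, and $\eta(t)=q(t)/p(t)-1$.  If a solution $h$ agrees with $\eta$ at
$t$ and at a point $z\in(-L,t)$, then
\[
  \eta\geq h\quad\text{on }(-L,z],\qquad \eta\leq h\quad\text{on }[z,t].
\]
\end{lemma}

\begin{proof}
The map $T$ is the quantile function of $p$ composed with the distribution
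function of $q$.  Hence $T(t)=t$, and $\omega:=T'=q/(p\circ T)$ is positive and
continuous on $(-L,t]$ and locally Lipschitz in the interior.

Write $p=e^{-V}$ on its support, let $V'$ be the right derivative of $V$, and
put $g(x)=\theta-\eps x$.  Differentiating $\log\omega=\log q+V\circ T$ gives
\begin{equation}\label{eq:omega}
  \omega'=g\omega+V'(T)\,\omega^2\qquad\text{almost everywhere}.
\end{equation}
Since $V(y)-\eps y^2/2$ is convex, the function $V'(T)-\eps T$ is
nondecreasing.  Thus the right side of \eqref{eq:omega} has locally bounded
variation, and $(V'(T))'\geq\eps\omega$ as measures.  Differentiate
\eqref{eq:omega} and substitute $V'(T)\omega=\omega'/\omega-g$.  As measures,
\begin{align*}
  \omega''&\geq-\eps\omega+g\omega'+\eps\omega^3+2V'(T)\,\omega\omega'\\
  &=\eps(\omega^3-\omega)-g\omega'+\frac{2(\omega')^2}{\omega}.
\end{align*}
Therefore
\[
  \cL\eta=\omega''+g\omega'-2\eps(\omega-1)
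  \geq\eps(\omega^3-3\omega+2)=\eps(\omega-1)^2(\omega+2)\geq0.
\]

The maximum principle now gives $\eta\leq h$ on $[z,t]$.  Suppose that
$\eta(x_0)<h(x_0)$ for some $x_0<z$.  Let $\tilde h$ be the solution that
agrees with $\eta$ at $x_0$ and $t$, so that $\eta\leq\tilde h$ on $[x_0,t]$.
The solution $\tilde h-h$ is negative at $x_0$, and its only zero is $t$.
Hence $\eta(z)\leq\tilde h(z)<h(z)$, a contradiction.
\end{proof}

\subsection{The endpoint value and the first two moments}

\begin{proposition}\label{prop:endpoint}
Let $q$ be as in \eqref{eq:reference}, with $L<\infty$ and $\int xq=0$.  There
are constants $\kappa,\nu>0$, depending only on $q$, such that every
$p\in\cP_\eps(t)$ satisfies
\begin{equation}\label{eq:endpoint}
  \int(x^2+\kappa x)\,p(x)\,dx\geq\int x^2q(x)\,dx
  +\nu\Bigl(1-\frac{q(t)}{p(t)}\Bigr).
\end{equation}
Equality holds only for $p=q$.
\end{proposition}

For example, if $\eps=0$ and $q$ is uniform on $[-1,1]$, the constants
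constructed below are $\kappa=1$ and $\nu=1/3$.

\begin{proof}
We first choose the constants.  Until the last paragraph, integrals without
limits are over $(-L,t)$.  Put
\[
  Q_0(x)=\int_{-L}^xq(y)\,dy,\qquad Q_1(x)=\int_{-L}^x2y\,q(y)\,dy.
\]
Because $q$ has mean zero, $Q_1$ vanishes at both ends and is negative in
between.  Let $h_1$ be the solution with $h_1(t)=0$ and $h_1'(t)=-1$.  It is
positive to the left of $t$.  Set
\[
  \kappa=-\frac{\int h_1Q_1}{\int h_1Q_0}>0,\qquad k=Q_1+\kappa Q_0.
\]
Then $\int h_1k=0$, while $k(-L)=0$ and $k(t)=\kappa>0$.  In particular $k$
takes negative values.  Its derivative $(2x+\kappa)q$ changes sign at most
once, from negative to positive.  So there is $z\in(-L,t)$ with $k<0$ on
$(-L,z)$ and $k>0$ on $(z,t]$.

Let $h_2$ be the solution with $h_2(z)=0$ and $h_2(t)=1$.  It has the same sign
as $k$ on $(-L,t]$, so $\nu:=\int h_2k>0$.  Every solution $h$ is the sum of
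$h(t)h_2$ and a multiple of $h_1$.  Consequently,
\begin{equation}\label{eq:solutions}
  \int hk=\nu h(t)\qquad\text{for every solution }h.
\end{equation}

Now take $p\in\cP_\eps(t)$, with $T$ and $\eta$ as in
Lemma~\ref{lem:transport}.  We have $T(x)-x=-\int_x^t\eta$, and Fubini's
theorem gives
\begin{equation}\label{eq:fubini}
  \int(2x+\kappa)(T-x)\,q=-\int\eta k.
\end{equation}
Its use is justified because $2x+\kappa$ is bounded and
$\int_x^t|\eta|\leq2t-T(x)-x$, which is integrable against $q$.  Let $h$ be the
solution that agrees with $\eta$ at $z$ and $t$.  By
Lemma~\ref{lem:transport}, $(\eta-h)k\leq0$ throughout $(-L,t]$.  With
\eqref{eq:solutions}, this gives $\int\eta k\leq\nu\eta(t)$.

Finally, expand $T^2+\kappa T$ about $x$ and use \eqref{eq:fubini}:
\begin{align*}
  \int_{\R}(x^2+\kappa x)\,p
  &=\int_{-L}^t(T^2+\kappa T)\,q\\
  &=\int_{-L}^tx^2q-\int_{-L}^t\eta k+\int_{-L}^t(T-x)^2q\\
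  &\geq\int_{-L}^tx^2q-\nu\eta(t)+\int_{-L}^t(T-x)^2q.
\end{align*}
Since $-\eta(t)=1-q(t)/p(t)$, this proves \eqref{eq:endpoint}.  Equality forces
$T(x)=x$, that is, $p=q$.
\end{proof}

\section{Second moments of stationary polyhedra}\label{sec:moment}

\subsection{Matching the comparison density to the rank}

Let $t>0$, and let $q$ be as in \eqref{eq:reference}, with $L<\infty$ and mean
zero.  Write $\sigma^2=\int x^2q$.  Integrating $(xq)'$ over $(-L,t)$ gives
\begin{equation}\label{eq:parts}
  tq(t)+Lq(-L)=1-\eps\sigma^2,
\end{equation}
where $q(-L)$ denotes the right limit.  We call $q$ \emph{$\beta$-matched} if
\begin{equation}\label{eq:matched}
  \beta t\,q(t)=1-\eps\sigma^2.
\end{equation}
By \eqref{eq:parts}, the even density with $\theta=0$ and $L=t$ is $2$-matched
for both values of $\eps$.  These two densities are all that
Theorem~\ref{thm:main} and its corollaries require.  The next lemma serves
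Theorem~\ref{thm:ranks}.

We recall some notation from \cite[Proposition~5.3]{Mul26a}.  Put
$r=\varphi/\Phi$ and $H(s)=s+r(s)$.  Then $H$ is an increasing bijection from
$\R$ onto $(0,\infty)$.  The function $\cF$ defined by
$\cF(H(s))=\log\Phi(s)+r(s)^2/2$ satisfies $\cF'(H(s))=r(s)$ and tends to zero
at infinity.

\begin{lemma}\label{lem:matched}
Let $\eps=1$ and $\beta>1$.  For each $t>0$ there is exactly one
$\beta$-matched density $q$.  Its endpoint value $A_\beta(t)=q(t)$ is
continuous in $t$, and $A_\beta(t)<\cF'(t)$.  In particular,
$\int_t^\infty A_\beta<-\cF(t)<\infty$.
\end{lemma}

\begin{proof}
For fixed $L>0$, the mean of $q$ has positive derivative in $\theta$ and runs
from $-L$ to $t$.  It therefore vanishes for exactly one $\theta$, which
depends continuously on $(L,t)$.  By \eqref{eq:parts}, the resulting density is
$\beta$-matched precisely when
\[
  \rho(L,t):=\frac{Lq(-L)}{tq(t)}=\beta-1.
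\]
If $L>t$, then $\theta>0$, so $\rho\leq(L/t)e^{(t^2-L^2)/2}$, which tends to
zero as $L\to\infty$.  If $L<t$, then $\theta<0$, so $q$ decreases on $[0,t]$
and $q(t)t^3/3\leq\sigma^2$.  Also $\sigma^2\leq Lt$, because
$\int(x+L)(t-x)q\geq0$.  Thus $\sigma^2$ and $q(t)$ tend to zero as $L\to0$,
and \eqref{eq:parts} gives $\rho\to\infty$.  This proves existence.

Suppose that $q$ and $\tilde q$ are both $\beta$-matched, with
$\tilde q(t)\geq q(t)$.  Then $\int x^2\tilde q\leq\int x^2q$ by
\eqref{eq:matched}.  Hence $p=\tilde q$ gives equality in \eqref{eq:endpoint},
and $\tilde q=q$.  So the jointly continuous function $\rho-(\beta-1)$ has a
single zero in $L$ and changes sign there.  That zero, and with it
$A_\beta(t)$, is continuous in $t$.

For the last claim, write $t=H(s)$ and let
$q_\infty(x)=\varphi(x-r(s))/\Phi(s)$ on $(-\infty,t]$.  This density has mean
zero, and $q_\infty(t)=r(s)=\cF'(t)$.  The difference $q-q_\infty$ is negative
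to the left of $-L$, and on $(-L,t]$ it has the sign of the affine function
$\log(q/q_\infty)$.  If $q(t)\geq q_\infty(t)$, the difference would be
nonpositive to the left of some point and nonnegative to its right.  Then $q$
would have a strictly larger mean than $q_\infty$, which is false.
\end{proof}

\subsection{The second-moment bound}

\begin{proposition}\label{prop:moment}
Let $m>d\geq2$ and $t>0$, let $(u,t)$ be stationary, and let $q$ be an
$(m/d)$-matched density with second moment $\sigma^2$.  Then
\[
  \int|x|^2\,d\mu\geq d\sigma^2.
\]
If equality holds, then $m=2d$ and the $u_i$ are an orthonormal basis together
with its negatives.
\end{proposition}

\begin{proof}
Put $\tau=\tr\Sigma/d$.  The trace of \eqref{eq:frame} and the matching
condition \eqref{eq:matched} give
\[
  t\sum_ia_i=d(1-\eps\tau),\qquad tm\,q(t)=d(1-\eps\sigma^2).
\]
Hence
\begin{equation}\label{eq:sum0}
  \sum_i\bigl(a_i-q(t)\bigr)=\frac{\eps d}{t}(\sigma^2-\tau).
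\end{equation}
The first identity in \eqref{eq:divergence} gives
\begin{equation}\label{eq:sum1}
  \sum_ia_i\int xp_i=\Bigl\langle\sum_ia_iu_i,\,b\Bigr\rangle=-\eps|b|^2\leq0.
\end{equation}
Since $\Sigma$ is a symmetric $d\times d$ matrix, $\tr\Sigma^2\geq d\tau^2$.
Therefore \eqref{eq:frame} also gives
\begin{equation}\label{eq:sum2}
  \sum_ia_i\int x^2p_i=\sum_ia_i\,u_i^{\trans}\Sigma u_i
  =\frac{\tr\Sigma-\eps\tr\Sigma^2}{t}
  \leq\frac{d\tau(1-\eps\tau)}{t}=\tau\sum_ia_i.
\end{equation}

By Lemma~\ref{lem:identities}, Proposition~\ref{prop:endpoint} applies to each
$p_i$, with $p_i(t)=a_i>0$.  Multiply \eqref{eq:endpoint} by $a_i$ and sum over
$i$.  By \eqref{eq:sum1} and \eqref{eq:sum2},
\[
  \tau\sum_ia_i\geq\sigma^2\sum_ia_i+\nu\sum_i\bigl(a_i-q(t)\bigr).
\]
In view of \eqref{eq:sum0}, this says that
\[
  (\tau-\sigma^2)\Bigl(\sum_ia_i+\frac{\nu\eps d}{t}\Bigr)\geq0.
\]
Thus $\tau\geq\sigma^2$.

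Suppose that $\tau=\sigma^2$.  Then every inequality used above is an equality.
In particular, $p_i=q$ for all $i$, and $\eps\Sigma=\eps\tau I_d$.  It follows
that $K$ lies in $\{\ip{u_i}{x}\geq-L\}$ and that $p_i(s)$ has a positive limit
as $s\downarrow-L$.  Because $K$ is closed, \eqref{eq:marginal} and the reverse
Fatou lemma show that $K\cap\{\ip{u_i}{x}=-L\}$ has positive
$(d-1)$-dimensional measure.  This set is a facet of $K$ with outer normal
$-u_i$.  Hence $-u_i$ is one of the $u_j$, and $L=t$.

Since $q$ has mean zero, $\theta=0$.  Comparing \eqref{eq:parts} with
\eqref{eq:matched} now gives $m=2d$.  All the $a_i$ equal $q(t)$, so
\eqref{eq:frame} shows that $\sum_iu_iu_i^{\trans}$ is a multiple of $I_d$.  By
taking traces, it equals $2I_d$.  Selecting one vector from each antipodal pair
gives $d$ vectors $v_j$ in $\R^d$ with $\sum_jv_jv_j^{\trans}=I_d$, and these
form an orthonormal basis.
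\end{proof}

\section{Proof of the stochastic comparison}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:ranks}]
Take $\eps=1$ and $\beta=m/d$.  For $u\in(S^{d-1})^m$ and $t>0$, put
\[
  \Delta(u,t)=\log\gamma_d(K(u,t))+m\int_t^\infty A_\beta(y)\,dy,
  \qquad \Delta_*(t)=\min_u\Delta(u,t).
\]
We must show that $\Delta_*\geq0$.  By dominated convergence $\Delta$ is
jointly continuous, so the minimum is attained and $\Delta_*$ is continuous.
Each $K(u,t)$ contains the centered ball of radius $t$.  Hence
$\Delta_*(t)\to0$ as $t\to\infty$.

Since $K(u,t)=tK(u,1)$,
\[
  \gamma_d(K(u,t))=(2\pi)^{-d/2}\,t^d\int_{K(u,1)}e^{-t^2|x|^2/2}\,dx.
\]
Differentiate this identity.  If $\sigma^2$ is the second moment of the
$\beta$-matched density at $t$, then $mtA_\beta(t)=d(1-\sigma^2)$, and
\begin{equation}\label{eq:derivative}
  t\,\partial_t\Delta(u,t)=d-\int|x|^2d\mu-mtA_\beta(t)
  =d\sigma^2-\int|x|^2d\mu.
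\end{equation}

Fix $t$, and let $u$ attain $\Delta_*(t)$.  By Lemma~\ref{lem:stationary} the
pair $(u,t)$ is stationary, so Proposition~\ref{prop:moment} and
\eqref{eq:derivative} give $\partial_t\Delta(u,t)\leq0$.  We have
$\Delta_*\leq\Delta(u,\cdot)$ with equality at $t$, and therefore
\[
  \limsup_{\delta\downarrow0}\frac{\Delta_*(t+\delta)-\Delta_*(t)}{\delta}\leq0.
\]
A continuous function with this property at every point is nonincreasing.
Since $\Delta_*$ tends to zero at infinity, it is nonnegative.  This proves
\eqref{eq:ranks}.

Suppose that $\Delta(u,t)=0$ for some $u$ and $t>0$.  Then $u$ attains
$\Delta_*(t)$, so $(u,t)$ is stationary.  The nonnegative function
$\Delta(u,\cdot)$ has a minimum at $t$, so \eqref{eq:derivative} vanishes.  The
equality statement of Proposition~\ref{prop:moment} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $d=1$, the probability is $2\Phi(t)-1$ if $u_1=-u_2$, and it is the larger
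number $\Phi(t)$ if $u_1=u_2$.  For $d\geq2$, apply Theorem~\ref{thm:ranks}
with
\[
  2d\int_t^\infty\frac{\varphi(y)}{2\Phi(y)-1}\,dy=-d\log\bigl(2\Phi(t)-1\bigr).
\]
A cross-polytope matrix gives equality, since $K$ is then a rotation of
$[-t,t]^d$.  For $t\leq0$ we have $\Pp\{\max_j|Z_j|\leq t\}=0$, so
\eqref{eq:main} is equivalent to the stated stochastic order.
\end{proof}

\begin{remark}[The gain over the regular simplex]\label{rem:gain}
Let $D_m$ be the distribution function of the regular-simplex maximum
$\sqrt{m/(m-1)}\,\max_i(Z_i-\bar Z)$, where $\bar Z=m^{-1}\sum_{i\leq m}Z_i$.
This is the lower bound supplied by \cite{Mul26b,JLTW26}.  Write $t=H(s)$.  If
the simplex maximum is at most $t$ and $\bar Z\leq-r(s)$, then
$\max_iZ_i\leq s$.  These two events are independent, so
\[
  D_m(t)\leq\frac{\Phi(s)^m}{\Phi(-\sqrt m\,r(s))}
  =\exp\{m\cF(t)+O(\log m)\}.
\]
By Lemma~\ref{lem:matched}, $-\int_t^\infty A_\beta>\cF(t)$.  Thus, for fixed
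$t>0$ and fixed $m/d>1$, the right side of \eqref{eq:ranks} exceeds $D_m(t)$ by
a factor that grows exponentially in $m$.
\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Gaussian maxima and decoding}

\begin{proof}[Proof of Corollary~\ref{cor:monotone}]
Realize the two maxima as their quantile functions evaluated at one uniform
random variable.  By Theorem~\ref{thm:main}, the first is then almost surely at
most the second.  Unless $G$ is a cross-polytope matrix, their laws differ, so
the inequality is strict with positive probability.  Apply $\psi$ and take
expectations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:codes}]
Combine \eqref{eq:ml} with Corollary~\ref{cor:monotone} for
$\psi(x)=e^{\lambda x}$.  It remains to evaluate the biorthogonal code.  When
$\lambda e_1$ is sent, decoding succeeds exactly when
$\lambda+Z_1>\max_{2\leq j\leq d}|Z_j|$, up to a null event, with the empty
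maximum read as zero.  Conditioning on $y=\lambda+Z_1$ gives the stated
integral.
\end{proof}

To obtain \eqref{eq:intro-smoothed}, put $G=\frac{m}{m-1}(R-J/m)$ and write
$X=\sqrt{(m-1)/m}\,\xi+B\one/\sqrt m$, with $B$ independent of $\xi$.  The first
inequality is Theorem~\ref{thm:main} applied conditionally on $B$.  Equality
holds when $G$ is a cross-polytope matrix.  For $d\geq2$ the corresponding $R$
is not $I_m$, so the second inequality follows from the fact that
\eqref{eq:mulgund} is strict for $R\neq I_m$ \cite[Remark~2.3]{Mul26a}.

\subsection{Mean width}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
Let $P$ be the convex hull of $\rho_1u_1,\ldots,\rho_{2d}u_{2d}$, where
$0\leq\rho_i\leq1$, the $u_i$ are unit vectors, and repetitions are allowed.
For $g\sim\gamma_d$, the mean width of $P$ is a dimensional constant times
$\E\max_i\rho_i\ip{u_i}{g}$.  By Theorem~\ref{thm:main},
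\[
  \E\max_i\rho_i\ip{u_i}{g}\leq\E\Bigl(\max_i\ip{u_i}{g}\Bigr)_+
  =\int_0^\infty\bigl(1-\gamma_d(K(u,t))\bigr)\,dt\leq\E\max_{j\leq d}|Z_j|.
\]
The last quantity is the value for the regular cross-polytope.  If equality
holds throughout, then the $u_i$ are the vertices of a regular cross-polytope,
which contains $P$.  Two nested compact convex sets with the same mean width
coincide.
\end{proof}

\subsection{Volume and surface area}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
Let $u$ list the unit outer normals of $P$, repeated if necessary to make $2d$
vectors, and put $K=K(u,1)$.  This polyhedron has the same normals as $P$, so
it is bounded.  After rescaling, \eqref{eq:main} states that
\begin{equation}\label{eq:laplace}
  \int_Ke^{-t^2|x|^2/2}\,dx\geq\int_{[-1,1]^d}e^{-t^2|x|^2/2}\,dx\qquad(t>0).
\end{equation}
Letting $t\downarrow0$ gives $\vol(K)\geq2^d$.  The same holds for every choice
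of $2d$ unit vectors.

Suppose that $\vol(K)=2^d$, and take $\eps=0$.  Then $u$ minimizes
$W(\cdot,1)$, so $(u,1)$ is stationary by Lemma~\ref{lem:stationary}.  The
constant terms in \eqref{eq:laplace} agree, and the terms of order $t^2$ give
$\int|x|^2d\mu\leq d/3$.  The uniform density on $[-1,1]$ is $2$-matched and
has $\sigma^2=1/3$.  Hence equality holds in Proposition~\ref{prop:moment}, and
$K$ is a cube.  If $P$ contains the unit ball, then $P\supseteq K$, and (i)
follows.

For (ii) we use Lindel\"of's reduction to circumscribed polytopes.  The support
function of $K$ equals one at each $u_i$, so
$\area(\partial P)=d\,V(P,\ldots,P,K)$, where $V$ denotes mixed volume.
Minkowski's first inequality \cite[Theorem~7.2.1]{Sch14} gives
\[
  \area(\partial P)\geq d\,\vol(P)^{(d-1)/d}\vol(K)^{1/d},
\]
with equality if and only if $P$ and $K$ are homothetic.  Now use
$\vol(K)\geq2^d$ and its equality case.
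\end{proof}

\section{Further questions}\label{sec:questions}

For the simplex, the Gaussian comparison has been lifted to each sphere
separately \cite{JLTW26}.  We have not proved the corresponding statement for
the cross-polytope.

\begin{problem}[$2d$ spherical caps]
Do $2d$ congruent caps on $S^{d-1}$, of any given radius, cover the largest
area when their centers form a regular cross-polytope?
\end{problem}

Theorem~\ref{thm:main} is this assertion averaged over the length of a Gaussian
vector.  A positive answer would also settle the case of $2d$ caps in the
covering conjecture of B\"or\"oczky and Wintsche \cite{BW03}.  Our argument
does not apply, because the marginals of the uncovered part of a sphere need
not be log-concave.

\begin{problem}[Intermediate ranks]
For $d+2\leq m<2d$, find the polytope of least volume with $m$ facets that
contains the unit ball of $\R^d$.  Is it a product of $m-d$ regular simplices
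whose dimensions differ by at most one?
\end{problem}

By Remark~\ref{rem:between}, the minimizer of Gaussian measure in this range
must vary with the threshold.  Theorem~\ref{thm:ranks} gives a lower bound, but
that bound is not attained there, and we do not claim that its exponential rate
is optimal.

\appendix
\section{The monotone ratio}\label{app:ratio}

This appendix proves Theorem~\ref{thm:ratio}.  Take $\eps=1$ and $c\in\R$, and
let $q=\varphi/\Phi(c)$ on $(-\infty,c]$.  Write $r=q(c)$, so that
$\int xq=-r$.  We need a one-sided version of
Proposition~\ref{prop:endpoint}.

\begin{lemma}\label{lem:one-sided}
There is $\nu>0$, depending only on $c$, such that every $p\in\cP_1(c)$
satisfies
\[
  \int xp(x)\,dx\geq-r+\nu\Bigl(1-\frac{r}{p(c)}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $T$ and $\eta$ be as in Lemma~\ref{lem:transport}, with $L=\infty$ and
$\theta=0$, and put $Q_0=\Phi/\Phi(c)$.  As in \eqref{eq:fubini},
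\[
  \int xp+r=\int_{-\infty}^c(T-x)\,q=-\int_{-\infty}^c\eta Q_0,
\]
and the last integral converges absolutely.

Here $\cL f=f''-xf'-2f$, and direct differentiation shows that
$h_0=1+x\Phi/\varphi$ and $xe^{x^2/2}$ are solutions.  The function
$h_0=\varphi^{-1}\int_{-\infty}^x\Phi$ is positive, and it is bounded on
$(-\infty,c]$.  The solution
\[
  h_1=\frac{ce^{c^2/2}}{h_0(c)}\,h_0-xe^{x^2/2}
\]
vanishes at $c$ and tends to $+\infty$ as $x\to-\infty$, so it is positive on
$(-\infty,c)$.  Moreover $\int_{-\infty}^ch_1Q_0=\infty$, because
$|x|e^{x^2/2}\Phi(x)\to(2\pi)^{-1/2}$ as $x\to-\infty$.

Put $h=\eta(c)h_0/h_0(c)$, and suppose that $\eta(z)>h(z)$ for some $z<c$.
Then $\eta$ agrees with $h+\delta h_1$ at $z$ and $c$ for some $\delta>0$.  By
Lemma~\ref{lem:transport}, $\eta\geq h+\delta h_1$ on $(-\infty,z]$, which
contradicts the integrability of $\eta Q_0$.  Hence $\eta\leq h$, and
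\[
  \int_{-\infty}^c\eta Q_0\leq\nu\eta(c),\qquad
  \nu=\frac1{h_0(c)}\int_{-\infty}^ch_0Q_0\in(0,\infty).
\]
Since $\eta(c)=r/p(c)-1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
Let $R$ be the Gram matrix of unit vectors $u_1,\ldots,u_m\in\R^m$.  Since
$R\succeq J/m$, the vector $\one$ is orthogonal to the kernel of $R$.  So some
$e\in\R^m$ satisfies $\ip{u_i}{e}=1$ for all $i$, and $K(u,c)$ has nonempty
interior for every $c$.  Define $a_i$ as in Section~\ref{sec:polyhedra} for one
representative of each distinct vector, and put $a_i=0$ for the repetitions.
Let $\bar a=m^{-1}\sum_ia_i$.

Write $F(c)=\Pp\{X\leq c\one\}>0$.  Distinct vectors tie with probability zero.
Splitting according to the vector that attains the maximum shows that $F$ is
absolutely continuous, with $F'/F=m\bar a$ almost everywhere.

For each $i$,
\[
  a_i\int xp_i\geq-ra_i+\nu(a_i-r).
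\]
This is trivial if $a_i=0$, and otherwise it follows from
Lemmas~\ref{lem:identities} and~\ref{lem:one-sided}.  By the first identity in
\eqref{eq:divergence}, the left sides add up to
\[
  -\Bigl|\sum_ia_iu_i\Bigr|^2=-a^{\trans}Ra\leq-m\bar a^2.
\]
Summing therefore gives $(\bar a-r)(\bar a+\nu)\leq0$, so $\bar a\leq r$.  Thus
$(\log F)'\leq m\varphi/\Phi=(\log\Phi^m)'$ almost everywhere, which proves the
theorem.
\end{proof}

\end{document}
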